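\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textwidth=16cm, textheight=24.5cm, marginratio=1:1]{geometry}
\usepackage[T1]{fontenc}
\usepackage{booktabs}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\charr}{char}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
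\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Pt}{\widetilde{P}}
\newcommand{\Vbar}{\overline{V}}

\begin{document}

\title[Hilbert functions of Gorenstein algebras are universal]{Hilbert functions of local Gorenstein algebras in three variables are universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Iarrobino asked which sequences are Hilbert functions of finite Gorenstein, or complete intersection, quotients of $\kk[\![x,y,z]\!]$. We show that over every infinite field both questions are equivalent to solving arbitrary polynomial equations. To a system of equations with integer coefficients we attach an explicit sequence. If the system has a solution in $\kk$, the sequence is the Hilbert function of a complete intersection. Otherwise it is not the Hilbert function of any Gorenstein algebra. Hence the possible Hilbert functions depend on the characteristic and on the arithmetic of $\kk$, and recognising them is NP-hard even over $\mathbb{C}$. The proof reads the vanishing of Toeplitz minors off the Hilbert function.
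\end{abstract}
\maketitle

\section{Introduction}

Let $(A,\mm)$ be a finite local $\kk$-algebra with residue field $\kk$ and let $H_A(j)=\dim_\kk\mm^j/\mm^{j+1}$ be its Hilbert function. The functions that occur are those satisfying Macaulay's growth bound. For Gorenstein $A$, two classical cases are equally well understood. If $H_A(1)\le2$, the only further condition is that $H_A$ never falls by more than one~\cite{Mac04}. If $H_A(1)=3$ and $A$ is \emph{graded}, Stanley~\cite{Sta78} derived a numerical characterisation from the Buchsbaum--Eisenbud theorem~\cite{BE77}. Both criteria are easy to check and neither involves the field.

The next case is that of arbitrary Gorenstein quotients of $\kk[\![x,y,z]\!]$ and, among them, of complete intersections. The problem of describing their Hilbert functions was posed by Iarrobino~\cite{Iar94}; see~\cite[\S1]{JMR23} for its history. It is recalled as open in~\cite[\S2.2]{Jel25}, where the classification of non-graded Gorenstein algebras is one of the reasons for introducing the Iarrobino scheme. Previous work includes the following.
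\begin{enumerate}
\item Iarrobino's symmetric decomposition gives necessary conditions~\cite{Iar94,IMM21}.
\item Masuti and Rossi~\cite{MR18} solved the Gorenstein problem in socle degree four.
\item Jelisiejew, Masuti and Rossi~\cite{JMR23} solved both problems for sequences $(1,3,3,\ldots)$.
\end{enumerate}
In this paper we prove that in general there is no criterion like those of Macaulay and Stanley.

\subsection{Hilbert functions and polynomial equations}

We say that $H$ is a \emph{Gorenstein sequence over $\kk$} if it is the Hilbert function of a finite Gorenstein quotient of $\kk[\![x,y,z]\!]$. It is a \emph{complete intersection sequence over $\kk$} if the quotient can be defined by three equations.

\begin{theorem}[\S\ref{ssec:proofs}]\label{thm:main}
Let $\cE$ be a finite system of polynomial equations with integer coefficients. One can write down in polynomial time, with entries in unary, two sequences $H_\cE$ and $H'_\cE$ of the form $(1,3,\ldots,2,1)$ with the following property. Let $\kk$ be an infinite field. Put $H=H_\cE$ if $\charr\kk\ne2$ and $H=H'_\cE$ if $\charr\kk=2$. Then the following are equivalent:
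\begin{enumerate}
\item $\cE$ has a solution in $\kk$,
\item $H$ is a complete intersection sequence over $\kk$,
\item $H$ is a Gorenstein sequence over $\kk$.
\end{enumerate}
Moreover, $H_\cE$ is never a Gorenstein sequence in characteristic two.
\end{theorem}

Versions of Murphy's Law for Hilbert schemes~\cite{Vak06,Jel20} describe the neighbourhood of a well chosen point. Theorem~\ref{thm:main} concerns the emptiness of a whole stratum, so we have to control \emph{every} Gorenstein algebra with Hilbert function $H$. We are given nothing else about the algebra, in particular neither its symmetric decomposition nor its number of equations.

The link to equations is provided by Toeplitz minors. For $a=(a_0,\ldots,a_{m-1})\in\kk^m$, with $a_i=0$ for $i<0$, put
\[
\Delta_{i,k}(a)=\det\big(a_{i+j-j'}\big)_{0\le j,j'<k}.
\]
A \emph{pattern of size $m$} is a subset $\cZ$ of the triangle $\{(i,k)\mid i,k\ge1,\ i+k\le m\}$. We say that $a$ \emph{realises} $\cZ$ if $a_0\neq0$ and, within the triangle, $\Delta_{i,k}(a)$ vanishes exactly for $(i,k)\in\cZ$. The array of these minors is known as the number wall of $a$~\cite[\S3]{ANL18}. Its zeros describe the blocks of the Pad\'e table~\cite{Gra72}.

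\begin{theorem}[Propositions~\ref{prop:necessity} and~\ref{prop:sufficiency}]\label{thm:patterns}
Let $\cZ$ be a pattern of size $m\ge2$ and let $H_\cZ$ be the sequence of Definition~\ref{def:H}. Over an infinite field the following are equivalent: $\cZ$ is realisable, $H_\cZ$ is a complete intersection sequence, $H_\cZ$ is a Gorenstein sequence.
\end{theorem}

In \S\ref{sec:universal} we show that realisability of patterns encodes arbitrary equations.

\subsection{Applications}

\subsubsection{Dependence on the field}

Any three power series in characteristic $p$ can be lifted to characteristic zero. The Hilbert function that they define need not occur there.

\begin{corollary}\label{cor:fields}
The following hold both for Gorenstein and for complete intersection sequences, where $\kk$ ranges over infinite fields.
\begin{enumerate}
\item For every prime $p$ some sequence occurs over $\kk$ if and only if $\charr\kk=p$.
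\item For every integer $N\ge1$ some sequence occurs over $\kk$ if and only if $2N\neq0$ in $\kk$.
\item For every number field $K$ some sequence occurs over a field $\kk$ of characteristic zero if and only if $K$ embeds into $\kk$.
\end{enumerate}
\end{corollary}

\subsubsection{Complexity}

Fixing the field does not make the problem easy.

\begin{corollary}\label{cor:complexity}
Fix an infinite field $\kk$. Deciding whether a sequence, written in unary, is a Gorenstein sequence over $\kk$ is polynomial-time equivalent to deciding whether a system of equations with integer coefficients has a solution in $\kk$. In particular it is NP-hard. The same holds for complete intersection sequences.
\end{corollary}

Over $\mathbb{R}$ the problem is thus complete for the existential theory of the reals. Over $\mathbb{Q}$ it is equivalent to Hilbert's tenth problem for $\mathbb{Q}$, whose undecidability is announced in the preprint~\cite{Ope26}. We do not use that result.

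\subsubsection{The Iarrobino scheme}

By~\cite[\S4.5]{Jel25}, an oriented Gorenstein scheme $\Spec(A)\subseteq\mathbb{A}^3$ supported at the origin has a torus limit in the Iarrobino scheme, and the limit lies over $\Spec(\gr A)$. Consider the torus-fixed points lying over graded algebras with Hilbert function $H$. Their attracting set contains a $\kk$-point of the unbroken locus exactly when $H$ is a Gorenstein sequence over $\kk$. So Corollaries~\ref{cor:fields} and~\ref{cor:complexity} also apply to the question of which of these Bia{\l}ynicki-Birula strata meet the unbroken locus.

\subsection{The method}

The sequence $H_\cZ$ rises, stays constant for a long time, and falls. Duality forces a Gorenstein algebra with this Hilbert function to come from a space curve singularity $B$ which has the same blow-up as its plane projection. The rising part is the Hilbert function of $B$. The falling part is the Hilbert function of the filtration induced from the blow-up. Together they force $B$ to lie on a surface whose equation is close to $qz=\beta$, with $q$ and $\beta$ independent of $z$. The falling part then counts the poles of $z,z^2,z^3,\ldots$ on this surface. Different powers of $z$ contribute in widely separated degrees, so we can read off the Smith normal forms of many powers of one operator. These determine which Toeplitz minors vanish.

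Several ideas come from elsewhere. Passing to the plane projection is the main step in~\cite{JMR23}. Gorenstein algebras are built from canonical ideals of one-dimensional rings in~\cite{Boi99}. The block structure of Hankel matrices is classical~\cite{GL83}, and vanishing Hankel determinants are related to Jordan types in two variables in~\cite{AIK20}. The passage from equations to incidences is von Staudt's, as in Mn\"ev's theorem~\cite{Mne88}.

Our sequences are very long and we have not tried to shorten them. We do not prove the equivalences over finite fields.

\section{Preliminaries}

We write $\OO=\kk[\![x]\!]$, $P=\kk[\![x,y]\!]$ and $R=\kk[\![x,y,z]\!]$. The maximal ideal of $P$ is $\nn$. The maximal ideal of $R$ and of its quotients is $\mm$. A bar over a polynomial denotes reduction modulo $x$. We use a further variable $Y$ and always put $y=xY$.

\subsection{Exponents}

Let $q\in\OO[Y]$ be monic of degree $c$ and let $\Gamma=\OO[Y]/(q)$. The image of $P$ in $\Gamma$ is $\bigoplus_{i<c}\OO x^iY^i$, which contains $x^c\Gamma$. Multiplication by $p\in\Gamma$ has a Smith normal form $\operatorname{diag}(x^{\lambda_1},\ldots,x^{\lambda_c})$ with $\lambda_1\le\ldots\le\lambda_c\le\infty$. We call $\lambda$ the \emph{exponents} of $p$ modulo $q$, and we put
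\[
D_\lambda(i)=\#\{t\mid\lambda_t+t-1\le i\}.
\]
The function $D_\lambda$ determines $\lambda$. If all exponents are finite, then
\begin{equation}\label{eq:area}
\sum_{i\ge0}\big(c-D_\lambda(i)\big)=\sum_t\lambda_t+\binom c2 .
\end{equation}

\begin{lemma}\label{lem:smith}
If $p$ has exponents $\lambda$, then $(Pp\cap x^i\Gamma)/(Pp\cap x^{i+1}\Gamma)$ has dimension $D_\lambda(i)$.
\end{lemma}
\begin{proof}
Let $\mathfrak b_t=\{u\in\Gamma\mid up\in x^{\lambda_t}\Gamma\}$, where $x^\infty=0$. As an $\OO$-module, the ring $\Gamma/\mathfrak b_t$ needs at most $t-1$ generators, so it is generated by $1,Y,\ldots,Y^{t-2}$. Hence $\mathfrak b_t$ contains a monic polynomial $u_t$ of degree $t-1$. The $u_t$ form a basis of $\Gamma$, so the elements $u_tp=x^{\lambda_t}v_t$ with $\lambda_t<\infty$ form a basis of $p\Gamma$. Comparing maximal minors with the Smith form shows that these $v_t$ are independent modulo $x$. The elements $x^{t-1}u_t$ form a basis of the image of $P$, so $Pp=\bigoplus\OO x^{\lambda_t+t-1}v_t$.
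\end{proof}

\subsection{Patterns and exponents of powers}\label{ssec:lambda}

Let $\cZ$ be a pattern of size $m$ and let $1\le J\le m$. List the integers $k\in[0,J]$ with $(J-k,k)\notin\cZ$ as $0=k_0<k_1<\ldots$; the last one is $J$. Let $\lambda^{(J)}$ be the nondecreasing sequence of length $m$ that consists of $m-J$ zeros followed, for $l=1,2,\ldots$, by
\[
k_l-k_{l-1}\quad\text{copies of}\quad m-J+k_{l-1}+k_l .
\]
Its entries are smaller than $2m$ and their sum is $mJ$. In particular $\lambda^{(1)}=(0,\ldots,0,m)$. The sum of the first $k$ nonzero entries is at least $k(m-J+k)$, with equality exactly when $k$ is one of the $k_l$.

\begin{lemma}\label{lem:toeplitz}
\leavevmode
\begin{enumerate}
\item If $a$ realises $\cZ$ and $q_1=Y^m+\sum_{i<m}a_ix^{m-i}Y^i$, then $Y^J$ has exponents $\lambda^{(J)}$ modulo $q_1$ for $1\le J\le m$.
\item Conversely, let $q_1\in\OO[Y]$ be monic of degree $m$, and suppose that $p^J$ has exponents $\lambda^{(J)}$ modulo $q_1$ for $1\le J\le m$. Then $\cZ$ is realisable over $\kk$.
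\end{enumerate}
\end{lemma}
\begin{proof}
For $\chi=\sum\chi_iT^i\in\OO[T]$, the $\OO$-module $\OO[T]/(\chi,T^J)$ is presented by the matrix $(\chi_{i-j})_{0\le i,j<J}$.

(1) Take $\chi=q_1$ and reverse the order of the rows. The matrix becomes $x^{m-J+1}XGX$, where $X=\operatorname{diag}(1,x,\ldots,x^{J-1})$ and $G=(a_{J-1-i-j})$. The Hankel matrix $G$ is invertible and its leading minors are $\pm\Delta_{J-k,k}(a)$. It is the Gram matrix of a form $\psi(uv)$ on polynomials of degree less than $J$, for a functional $\psi$ on $\kk[T]$.

Let $k=k_{l-1}$. There is a monic $u$ of degree $k$ orthogonal to all polynomials of lower degree. Let $k'\in(k,J]$ be minimal with $\psi(T^{k'-1}u)\ne0$. The polynomials $T^{i-k}u$ with $k\le i<k'$ are orthogonal to all polynomials of degree less than $k$. The $(i,j)$ entry of their Gram matrix is zero for $i+j<k+k'-1$ and nonzero for $i+j=k+k'-1$. It follows that $k'=k_l$. Thus there is an upper unitriangular $U$ over $\kk$ such that $U^\top GU$ is block diagonal with these blocks. Since $X^{-1}UX$ is invertible over $\OO$, replacing $G$ by $U^\top GU$ does not change the Smith form of $XGX$. The $l$-th block of $XU^\top GUX$ is $x^{k_{l-1}+k_l-1}$ times an invertible matrix, which proves (1).

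(2) Let $\Gamma=\OO[Y]/(q_1)$ and let $\chi$ be the characteristic polynomial of $p$. Since $\Gamma/(p,x)=\kk$, the map $\OO[T]/(\chi,T^J)\to\Gamma/(p^J)$ with $T\mapsto p$ is surjective. Both sides have length $mJ$, so it is an isomorphism. Hence the Smith form of $(\chi_{i-j})_{0\le i,j<J}$ is given by the $J$ nonzero entries of $\lambda^{(J)}$. They are at least $m-J+1$, so $x^{m-J+1}$ divides $\chi_{J-1}$. For $i<m$ let $a_i$ be the coefficient of $x^{m-i}$ in $\chi_i$. Then $a_0\ne0$.

The $k\times k$ minor with rows $I$ and columns $I'$ has order at least $km-\sum I+\sum I'$. This bound is smallest only for the lower left corner. There it equals $k(m-J+k)$, and the corresponding coefficient of the minor is $\Delta_{J-k,k}(a)$. So $\Delta_{J-k,k}(a)\neq0$ if and only if the first $k$ nonzero entries of $\lambda^{(J)}$ add up to $k(m-J+k)$, that is, if and only if $(J-k,k)\notin\cZ$.
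\end{proof}

\section{Patterns are universal}\label{sec:universal}

Rescaling a sequence $a$ does not change its pattern, so in this section $a_0=1$. We define $b$ by $\sum b_iT^i=(\sum a_iT^i)^{-1}$. The two Jacobi--Trudi formulas for a rectangular partition give
\begin{equation}\label{eq:jacobi}
\Delta_{i,k}(a)=\pm\Delta_{k,i}(b).
\end{equation}
In particular a pattern prescribes the supports of both $a$ and $b$.

\begin{example}\label{ex:two}
Let $\cZ$ be the pattern of $(1,0,1,1,0,0)$ over $\mathbb{F}_2$. Every realisation has $a_1=a_5=0$, $a_2a_3\ne0$ and $0=b_5=2a_2a_3$. So $\cZ$ is realisable over $\kk$ if and only if $\charr\kk=2$.
\end{example}

It is easy to impose further equations in this way. The difficulty is that a pattern also prescribes all the other minors, so their vanishing must not depend on the solution.

\subsection{Incidence problems}

An \emph{incidence problem} consists of finite sets of points and lines, with some point-line pairs marked as incident and some others as non-incident. A \emph{realisation} over $\kk$ is a choice of nonzero vectors $\mathbf p_\alpha\in\kk^3$ and nonzero covectors $\mathbf l_\beta$ such that, for each marked pair, $\langle\mathbf p_\alpha,\mathbf l_\beta\rangle=0$ if and only if the pair is marked as incident.

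\begin{lemma}[von Staudt]\label{lem:staudt}
From $\cE$ one can construct in polynomial time an incidence problem, with at least four points and at least one non-incident pair, which is realisable over a field exactly when $\cE$ has a solution in it.
\end{lemma}
\begin{proof}
After adding variables, every equation reads $\xi+\eta=\vartheta$ or $\xi\eta=\vartheta$, where each letter is a variable, $0$ or $1$. Take four points and six lines, each incident to one pair of the points and non-incident to the other two. The points form a projective frame, which we take to be $(0,0)$, $(1,1)$ and the directions of the two axes. Represent a variable $\xi$ by a point $(\xi,\xi)$ on the diagonal and off the line at infinity. Collinearity of three points is expressed by a new line. Two collinearities define the point $(\xi,\eta)$. Let $\delta$ be the point at infinity collinear with $(0,1)$ and $(1,0)$. Then $\xi+\eta=\vartheta$ says that $(\xi,\eta)$, $(\vartheta,0)$, $\delta$ are collinear, and $\xi\eta=\vartheta$ says that $(0,0)$, $(1,\xi)$, $(\eta,\vartheta)$ are collinear.
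\end{proof}

\subsection{The pattern of an incidence problem}

\begin{proposition}\label{prop:universal}
From an incidence problem as in Lemma~\ref{lem:staudt} one can construct in polynomial time patterns $\cZ$ and $\cZ'$ of polynomial size with the following properties. Over an infinite field of characteristic different from two, $\cZ$ is realisable if and only if the problem is. Over an infinite field of characteristic two the same holds for $\cZ'$, while $\cZ$ is not realisable.
\end{proposition}

\begin{proof}
Index the points by $0\le\alpha<u$ and the lines by $1\le\beta\le v$. All intervals below consist of integers. Put
\[
L=6u,\qquad W=10L(v+1),\qquad N=2W,\qquad X_\beta=N+W+10L\beta+1,\qquad U=[N,N+L).
\]
The \emph{block} of the point $\alpha$ is $N+3\alpha+\{0,1,2\}$. The remaining data are given in the table, with one \emph{test} for each marked pair $(\alpha,\beta)$.
\[
\begin{array}{lll}
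\toprule
&\text{for }\cZ&\text{for }\cZ'\\
\midrule
\text{size }m&3N&4N\\
\text{block of }\beta&X_\beta+\{0,1,2\}&X_\beta+\{0,2,4\}\\
\text{zone of }\beta&(X_\beta-L,\,X_\beta+3u)&\text{odd integers in }(X_\beta-2L,\,X_\beta+6u)\\
\text{test }\tau_{\alpha\beta}&N+X_\beta+3\alpha+2&2N+X_\beta+6\alpha+4\\
\bottomrule
\end{array}
\]
The zones lie below $2N$ and the tests lie in $(m-W,m)$. Two tests differ by at least $3$ in the first case and by at least $6$ in the second. An element of $U\cup[N+W,\infty)$ is \emph{free} if it lies in no block, lies in no zone and is not a test. Let $S$ consist of the free integers and the blocks.

\emph{Step 1: the tests.} Let $a$ be supported on $\{0\}\cup S$. Read vectors $\mathbf p_\alpha$ from the blocks of the points and, backwards, covectors $\mathbf l_\beta$ from the blocks of the lines. With $a_+=\sum_{i>0}a_iT^i$ we have $b=1-a_++a_+^2-a_+^3$ modulo $T^{4N}$. In particular $b_i=-a_i$ for $0<i<2N$. Let $\tau=\tau_{\alpha\beta}$.

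In the first case $b_\tau=\sum_{i+j=\tau}a_ia_j$. Since $2(N+L)<\tau<2(N+W)$, in a nonzero term exactly one index lies in $U$. The other one then lies in the zone of $\beta$, hence in its block. Therefore
\[
b_\tau=2\langle\mathbf p_\alpha,\mathbf l_\beta\rangle .
\]
In the second case assume that $\charr\kk=2$. As $\tau$ is odd, $b_\tau=\sum_{2i+j=\tau}a_i^2a_j$. In a nonzero term $i\in U$, and again $j$ lies in the zone of $\beta$. Therefore $b_\tau=\langle\mathbf p_\alpha^{[2]},\mathbf l_\beta\rangle$, where $[2]$ squares the coordinates.

\emph{Step 2: minors which always vanish.} Call $(i,k)$ with $i\ge k\ge1$ \emph{good} if $i\in S$, or if there is a $j$ with $j<i<j+k$ such that $j$ and $j+k$ lie in $S$ and one of them is free. Let $c$ be a sequence supported on $\{0\}$, $S$ and the tests. We claim that $\Delta_{i,k}(c)=0$ if $(i,k)$ is not good, unless $k=1$ and $i$ is a test.

For $i<N$ the matrix is strictly triangular. Let $i\ge N$, $i\notin S$, and let $l<i<l'$ be the nearest elements of $S$. If $k<l'-l$, then either $i$ is a test and $k=1$, or $c$ vanishes on $(l,l')$ and the row with index $\min(l'-i-1,k-1)$ is zero. So assume that $k\ge l'-l$.

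In the first case we show that $(i,k)$ is good.
\begin{itemize}
\item Let $i$ be a test. Take $j=i-1$, unless $i-1+k$ is a test. In that event $k\ge4$, and we take $j=i-2$.
\item Let $(l,l')=(N+L-1,N+W)$. If $l+k$ is free, take $j=l$. If it is a test, take $j=l-1$. Otherwise it lies in the zone of some $\beta$. If $l+k\ge X_\beta$, take $j=X_\beta-k$, which is a free element of $U$. If $l+k<X_\beta$, take $j=X_\beta-L-k$; then $j\in U$ and $j+k$ is free.
\item Let $i$ lie in the zone of $\beta$ and write $X=X_\beta$. Outside this zone all of $[X-9L,X+9L]$ is free. For $k\le8L$ take $j=X-k$ if $i<X$, and $j=X+2$ if $i>X$. For $k>8L$ take $j\in[X-4L,X-L]$ with $j+k$ free. Such a $j$ exists because zones are shorter than $2L$.
\end{itemize}

In the second case all even integers from $N+W$ on are free. If $i<N+W$, take $j=l$ or $j=l-1$. Otherwise $i$ is odd and larger than the free odd integer $N+W+1$. For $k$ even take $j=i-1$. Let $k\ge3$ be odd. If $S$ has an odd element in $(i-k,i)$, take it as $j$. If not, then $i-k>N+W$, and any odd element of $S\cap(i,i+k)$ can be taken as $j+k$. Suppose finally that $(i-k,i+k)$ contains no odd element of $S$. Then it contains no test either, because $\tau\pm2$ is free for each test $\tau$. So the entries with $j-j'$ even vanish, and a matrix of odd size with this property is singular. This proves the claim.

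\emph{Step 3: the pattern.} Declare that $(i,k)$ is outside the pattern if and only if $(\max(i,k),\min(i,k))$ is good, or $(i,k)=(1,\tau_{\alpha\beta})$ for a non-incident pair. A sequence realising this pattern has support $(\{0\}\cup S)\cap[0,m)$, and $b_{\tau_{\alpha\beta}}$ vanishes exactly for the incident pairs. By Step~1 it gives a realisation of the incidence problem. In the first case it also forces $2\ne0$.

Conversely, let $(\mathbf p_\alpha,\mathbf l_\beta)$ be a realisation over an infinite field of the relevant characteristic. Consider the following family of sequences $a$ supported on $\{0\}\cup S$. Choose $g\in\mathrm{GL}_3$. In the block of $\alpha$ put any multiple of $g\mathbf p_\alpha$. In the block of $\beta$ put any multiple of $\mathbf l_\beta g^{-1}$, or in the second case of $(\mathbf l_\beta g^{-1})^{[2]}$. Choose the free entries arbitrarily. The parameter space is open in an affine space, and $b_{\tau_{\alpha\beta}}$ vanishes identically on it exactly for the incident pairs. By Step~2 and~\eqref{eq:jacobi}, it remains to show that for good $(i,k)$ neither $\Delta_{i,k}(a)$ nor $\Delta_{i,k}(b)$ vanishes identically. A general $\kk$-point of the family will then realise the pattern.

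Let $c=1+T^i$ if $i\in S$, and otherwise let $c=1+T^j+T^{j+k}$ with $j$ as in Step~2. The matrix defining $\Delta_{i,k}(c)$ is a permutation matrix. At most one position in the support of $c$ lies in a block. We may scale all other blocks to zero, and $\mathrm{GL}_3$ is transitive on nonzero vectors and on nonzero covectors. So $c$ occurs in the family as $a$. It also occurs as $b$: change the sign of the block and solve recursively for the free entries of $a$. The entries of $b$ at the tests vanish, because at most one block is nonzero.
\end{proof}

\section{Space curves and their two Hilbert functions}

\subsection{The sequence of a pattern}

From now on $\cZ$ is a pattern of size $m\ge2$. We fix the constants
\[
n=2m,\qquad d=m^2+2m,\qquad\sigma=m^2+m,\qquad r=10m^3,\qquad h=r-m-1,\qquad e=(m+2)r .
\]
All that matters about $r$ is that it is large. The estimates below follow from
\begin{equation}\label{eq:estimates}
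r>3\sigma+d,\qquad h>(m+1)\sigma+d+m .
\end{equation}
Let $\lambda^{(0)}$ consist of $n$ zeros and let $\lambda^{(1)},\ldots,\lambda^{(m)}$ be as in \S\ref{ssec:lambda}. Together they have $d$ entries $\lambda^{(J)}_i$. Number the pairs $(J,i)$ lexicographically by $t=1,\ldots,d$ and put
\[
\omega_t=J+i,\qquad\nu_t=(r-1)(J+1)+\lambda_i^{(J)}.
\]
The numbers $\nu_t$ are nondecreasing.

\begin{definition}\label{def:H}
For $j\ge0$ let
\[
C^+(j)=\#\{t\mid\omega_t\le j<e-t-\nu_t\},\qquad C^-(j)=\#\{t\mid\omega_t+\nu_t\le j<e-t\},
\]
and let $H^\pm(j)=\min(j+1,e)+C^\pm(j)$. The sequence $H_\cZ$ is given by
\[
H_\cZ(j)=H^+(j),\qquad H_\cZ(6e-1-j)=H^-(j)\qquad\text{for }0\le j<3e,
\]
and $H_\cZ(j)=0$ for $j\ge6e$.
\end{definition}

We have $H^+(1)=3$, $H^-(1)=2$, and $H^\pm(j)=e$ for $j\ge e-1$. Every interval $[\omega_t,e-t-\nu_t)$ contains $[n,d+n+2]$. The intervals counted by $C^-$ are translates of those counted by $C^+$, so
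\begin{equation}\label{eq:balance}
\sum_jC^+(j)=\sum_jC^-(j).
\end{equation}
Finally, $C^-(j)=0$ for $j<r$. For $0\le i<r$ and $r(J+1)+i<e-d$ we have
\begin{equation}\label{eq:levels}
C^-\big(r(J+1)+i\big)=
\begin{cases}
\min(i+1,n)&\text{if }J=0,\\
n+(J-1)m+D_{\lambda^{(J)}}(i)&\text{if }1\le J\le m.
\end{cases}
\end{equation}

\subsection{Admissible curves}

\begin{definition}
Let $g\in\OO[Y]$ be monic of degree $e$, let $\Lambda=\OO[Y]/(g)$ and let $\Phi\in x^2\OO[Y]$. The image $B$ of the map $R\to\Lambda$ given by $y\mapsto xY$, $z\mapsto\Phi$ is an \emph{admissible curve}. We write $B_0$ for the image of $P$ and put $M=B/B_0$.
\end{definition}

The ring $B$ is free of rank $e$ over $\OO$. From $B_0=\bigoplus_{i<e}\OO x^iY^i$ we get $B_0\cap x^j\Lambda=\nn^jB_0$ for all $j$, and $\nn^jB_0=\mm^jB=x^j\Lambda$ for $j\ge e-1$.

Let $H_B^+$ and $H_B^-$ be the Hilbert functions of the filtrations $\mm^jB$ and $B\cap x^j\Lambda$. Both filtrations induce the $\nn$-adic one on $B_0$. Hence
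\[
H_B^\pm(j)=\min(j+1,e)+C_B^\pm(j),
\]
where $C_B^\pm$ are the Hilbert functions of the induced filtrations on the $P$-module $M$. We write $M^j$ for the image of $\mm^j$ in $M$.

\subsection{Principal parts}\label{ssec:principal}

We compute $C_B^-$ by counting poles. The degree of a rational function is the degree of its numerator minus the degree of its denominator. Put
\[
V=\kk(Y)[\![x]\!],\qquad\Pt=\kk[Y][\![x]\!],\qquad V_0=\Big\{\sum v_jx^j\in V\ \Big|\ \deg v_j\le j\Big\},\qquad\pp=Y^{-1}V_0 .
\]
We write $O(x^j)$ for an element of $x^jV$. The set $V_0$ is a subring, $\pp$ is an ideal of it, and $1+\pp$ is a group. We have $\Pt\cap V_0=P$, $P\cap\pp=xP$ and $P\cap x^jV=\nn^j$. A monic $q\in\OO[Y]$ of degree $c$ lies in $Y^c(1+\pp)$, and $\Pt/(q)=\OO[Y]/(q)$.

Let $\Vbar=V/(\Pt+Y^{-e}V_0)$, filtered by the images of $x^jV$. Then $\gr_j\Vbar$ is $\kk(Y)$ modulo polynomials and functions of degree at most $j-e$. It has dimension $e-1-j$ for $j<e$ and is zero afterwards. For a polynomial $\rho\neq0$ the map
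\begin{equation}\label{eq:maxrank}
\rho^{-1}\kk[Y]/\kk[Y]\longrightarrow\gr_j\Vbar
\end{equation}
has maximal rank, since its source has a basis of fractions of degrees $-1,\ldots,-\deg\rho$. Division by $g$ defines a filtered $P$-linear map $\Lambda/B_0\to\Vbar$. It is bijective on each graded piece, and we use it to identify the two modules.

For the rest of this subsection, assume that $\Phi\in x^r\OO[Y]$ and that the ideal of $B$ contains an element
\begin{equation}\label{eq:surface}
f=x^nq\,z+z^2F-x^{n+r}\beta,
\end{equation}
where $q\in\OO[Y]$ is monic of degree $n$, $F\in\mm^{n-1}$, and $\beta\in\Pt$ satisfies $x^{n+r}\beta\in\nn^{n+r}$. For $w\in R$ and $v\in xV$ we abbreviate $w(x,xY,v)$ to $w(v)$. The map $v\mapsto(x^{n+r}\beta-v^2F(v))/(x^nq)$ is an $x$-adic contraction of $V_0\cap x^rV$. Its fixed point $\zeta$ satisfies $f(\zeta)=0$. Define
\[
\theta=\frac{\Phi-\zeta}{g},\qquad\pi\colon R\to V/\Pt,\quad\pi(w)=\frac{w(\Phi)-w(\zeta)}{g},\qquad\Pi=\pi(R).
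\]
The map $\pi$ is $P$-linear. It kills $P$, and it kills $fR$ because $f(\Phi)\in g\Pt$. Moreover
\begin{equation}\label{eq:powers}
\pi(z^{J+1})=\theta\cdot(\zeta^J+\Phi\zeta^{J-1}+\ldots+\Phi^J).
\end{equation}
Since $w(\zeta)/g\in Y^{-e}V_0$, the class of $w$ in $M$ is the image of $\pi(w)$ in $\Vbar$. Formulas that involve $\Pi$ are read modulo $\Pt$.

Let $\cL_j\subseteq\kk(Y)/\kk[Y]$ be the space of coefficients of $x^j$ in elements of $\Pi\cap x^jV$. We have $\cL_j+Y\cL_j\subseteq\cL_{j+1}$, and $C_B^-(j)$ is at least the dimension of the image of $\cL_j$ in $\gr_j\Vbar$.

\begin{lemma}\label{lem:principal}
\leavevmode
\begin{enumerate}
\item We have $\zeta=x^r\beta/q+O(x^{2r-1})$, and $\theta=x^r\gamma/q+O(x^{2r-1})$ for some $\gamma\in\Pt$.
\item Modulo $x^{r(J+1)}V$, the $\OO$-module $\Pi$ is generated by the $y^i\pi(z^{J'})$ with $i<n$ and $1\le J'\le J$.
\item For $j<e-2\sigma$ we have $C_B^-(j)=\dim\cL_j$.
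\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first formula is immediate. For the second, divide $f(\Phi)-f(\zeta)$ by $x^ng$ to get
\[
\theta\cdot\big(q+O(x^{r-1})\big)=f(\Phi)/(x^ng)\in x^{-n}\Pt\cap x^rV=x^r\Pt .
\]

(2) Modulo $x$, the element $f$ is $y^nz$ plus a multiple of $z^2$ plus a series in $y$. The series has order at least $n+r$, so it is divisible by $y^n$. Let $E$ be the quotient of $R/(x,f,z^{J+1})$ by the images of $\kk[\![y]\!]$ and of the span of the listed monomials $y^iz^{J'}$. We check that $E=0$. Give $y$ weight $1$ and $z$ weight $2$. Then $y^nz$ has weight $n+2$, and all other terms of $f$ modulo $x$ have larger weight. So division by $f$ writes any series in $y,z$ modulo $f$ as a series with no term divisible by $y^nz$, which gives $E=0$. The cokernel of $P\to R/(f,z^{J+1})$ is a finitely generated $P$-module, so it is $x$-adically separated and therefore generated over $\OO$ by the listed monomials. It remains to note that $\pi(z^{J+1}R)\subseteq x^{r(J+1)}V$.

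(3) By (2) with $J=m+1$, the module $\Pi$ has $n(m+1)=2\sigma$ generators modulo $x^eV$. For $j<e$ the space $\cL_j$ lies in the kernel of $x$ on $\Pi$ modulo $x^{j+1}V$, so $\dim\cL_j\le2\sigma$. Let $j<e-2\sigma$ and $0\ne v\in\cL_j$. The elements $v,Yv,\ldots,Y^{2\sigma}v$ of $\cL_{j+2\sigma}$ are dependent. Hence $v$ is a proper fraction whose denominator has degree at most $2\sigma$, and $\deg v\ge-2\sigma>j-e$. So $\cL_j\to\gr_j\Vbar$ is injective for all $j<e-2\sigma$, and (3) follows.
\end{proof}

The next lemma says that each power of $z$ brings new poles.

\begin{lemma}\label{lem:lower}
Suppose that $\zeta=x^rp/q_1+O(x^{r+h})$, where $p\in\Pt$, $q_1\in\OO[Y]$ is monic of degree $m$, and $x^m\in(p,q_1)\Pt$. Suppose that $\gamma$ is a unit modulo $qq_1$. Put $\rho_J=qq_1^J$. Then for $0\le J\le m$,
\begin{equation}\label{eq:lower}
x^{r(J+1)+\sigma}\rho_J^{-1}\Pt\subseteq\Pi+x^{r(J+1)+h-J\sigma}V .
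\end{equation}
If $1\le J\le m$ and $p^J$ has exponents $\mu$ modulo $q_1$, then
\[
\dim\cL_{r(J+1)+i}\ge n+(J-1)m+D_\mu(i)\qquad\text{for }0\le i\le\sigma .
\]
\end{lemma}
\begin{proof}
For $J=0$ use $P\theta\subseteq\Pi$ and $P\gamma+q\Pt\supseteq x^n\Pt$. Let $J\ge1$ and let $\Pi'$ be the right hand side of~\eqref{eq:lower}. Multiplying the inclusion for $J-1$ by $x^{r-\sigma}$ gives $x^{r(J+1)}\rho_{J-1}^{-1}\Pt\subseteq\Pi'$. By~\eqref{eq:powers},
\[
\pi(z^{J+1})\in x^{r(J+1)}\big(\gamma p^J\rho_J^{-1}+\rho_{J-1}^{-1}\Pt+x^hV\big).
\]
Therefore $\Pi'$ contains $x^{r(J+1)}\rho_J^{-1}(q_1\Pt+P\gamma p^J)$. Since $q_1\Pt+P\gamma p^J$ contains $x^{mJ+m}\Pt$, we get~\eqref{eq:lower}. Since $h-J\sigma>\sigma$ and $\deg\rho_{J-1}=n+(J-1)m$, Lemma~\ref{lem:smith} gives the bound on $\cL_{r(J+1)+i}$.
\end{proof}

\section{From a Gorenstein algebra to a pattern}

In this section $\kk$ is infinite.

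\subsection{The curve of a Gorenstein algebra}

\begin{lemma}\label{lem:curve}
If $H_\cZ$ is a Gorenstein sequence over $\kk$, then there is an admissible curve $B$ with $H_B^\pm=H^\pm$.
\end{lemma}
\begin{proof}
Let $A$ be Gorenstein with Hilbert function $H_\cZ$. We have $\mm^{6e-j}\subseteq(0:\mm^j)$, and by duality $(0:\mm^j)$ has the length of $A/\mm^j$. Comparing lengths by means of~\eqref{eq:balance}, we obtain
\begin{equation}\label{eq:loewy}
(0:\mm^j)=\mm^{6e-j}\qquad\text{for }e\le j\le5e .
\end{equation}
By the Eakin--Sathaye theorem~\cite{ES76}, if the residue field is infinite and $\mm^e$ has at most $e$ generators, then $\mm^e=x\mm^{e-1}$ for some $x\in\mm$. Here $x\notin\mm^2$, and we complete it to generators $x,y,z$ of $\mm$.

The module $U=\mm^e/\mm^{2e}$ has $e$ generators over $\OO/(x^e)$ and length $e^2$, so it is free. For $i=1,2$, multiplication by $x^i$ is a surjection $U\to\mm^{e+i}/\mm^{2e+i}$, hence a bijection. So we get commuting endomorphisms $Y=y/x$ and $Z=z/x$ of $U$. The monomials of degree $e$ are the elements $Y^iZ^jx^e$. Thus $U$ is a faithful cyclic module over $\Lambda'=\OO[Y,Z]\subseteq\operatorname{End}(U)$, and $\Lambda'\simeq U$.

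Let $\psi\colon A\to\Lambda'$ be the action of $A$, and let $0\le j\le e$. We have $\psi(w)\in x^j\Lambda'$ if and only if $w\mm^e\subseteq\mm^{e+j}$. By~\eqref{eq:loewy} this means that $w\mm^{6e-j}=0$. Hence $\ker\psi=\mm^e$, and the image of $A$ in $\Lambda'/x^j\Lambda'$ has the length of $\mm^{6e-j}$, which is $\sum_{i<j}H^-(i)$.

For $j=2$ this length is $3$. So $1,Y,Z$ span a two-dimensional subspace of $\Lambda'/x\Lambda'$, and we may choose $y,z$ so that $Z\in x\Lambda'$. Then $Y$ generates $\Lambda'$ over $\OO$, so $\Lambda'=\OO[Y]/(g,x^e)$ with $g$ monic of degree $e$. Lift $\psi(z)$ to $\Phi\in x^2\OO[Y]$. The resulting admissible curve has $B/\mm^eB=\psi(A)=A/\mm^e$. Hence $H_B^\pm(j)=H^\pm(j)$ for $j<e$. For larger $j$ both sides are equal to $e$.
\end{proof}

\subsection{The surface}

The next lemma is where the rising part of $H_\cZ$ is used.

\begin{lemma}\label{lem:surface}
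Let $B$ be an admissible curve with $H_B^\pm=H^\pm$. After a change of coordinates, $\Phi\in x^r\OO[Y]$ and the ideal of $B$ contains an element of the form~\eqref{eq:surface}.
\end{lemma}
\begin{proof}
Filter $\Lambda/B_0$ by the images of $x^j\Lambda$. The $j$-th graded piece is $\kk[Y]_{<e}/\kk[Y]_{\le j}$, on which $x$ acts by projection and $y$ by multiplication by $Y$ modulo $\bar g$. So the socle of the graded $\kk[x,y]$-module $\gr(\Lambda/B_0)$ is one-dimensional. Its submodule $\gr M$ is therefore dual, up to a shift, to a cyclic module $\kk[x,y]/\mathfrak a$. Since $C^-\le d$, the ideal $\mathfrak a$ contains a nonzero form of degree $d$.

Replace $x$ by $x+cy$ for a general $c\in\kk$, and $Y$ by $Y/(1+cY)$. This changes neither $B_0\subseteq B\subseteq\Lambda$ nor the filtrations, and the curve is admissible in the new coordinates. Now $x$ does not divide the form. So the kernel of $x$ on $\gr M$, and hence on $M$, has dimension at most $d$. It follows that
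\[
\dim M^n/xM^n=\dim(0:_{M^n}x)\le d=C^+(n)=\dim M^n/M^{n+1},
\]
and so $M^{n+1}=xM^n$.

Since $C^-(j)=0$ for $j<r$, we can subtract an element of $\nn^2$ from $z$ to get $\Phi\in x^r\OO[Y]$. From $y^nz\in M^{n+1}=xM^n$ we obtain an equation $z(y^n-xw)-b$ of $B$, with $w\in\mm^{n-1}$ and $b\in P$. The series $y^n-xw(x,y,0)$ has order $n$, so by Weierstrass preparation it is a unit of $P$ times $x^nq$, with $q\in\OO[Y]$ monic of degree $n$. The image of $b$ lies in $B_0\cap x^{n+r}\Lambda$ and the kernel of $P\to B_0$ lies in $\nn^e$, so $b\in\nn^{n+r}$. Dividing by the unit gives~\eqref{eq:surface}.
\end{proof}

\subsection{Reading off the exponents}

\begin{proposition}\label{prop:necessity}
If $H_\cZ$ is a Gorenstein sequence over an infinite field $\kk$, then $\cZ$ is realisable over $\kk$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:curve} and~\ref{lem:surface} we are in the setting of \S\ref{ssec:principal}. By Lemma~\ref{lem:principal}(3), the dimension of $\cL_j$ is given by~\eqref{eq:levels} for $r\le j<e-2\sigma$. This range includes $r(m+1)+\sigma$.

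\emph{The first power.} Modulo $x^{2r-1}V$ we have $\Pi=Px^r\gamma/q$. Since $\dim\cL_{r+i}=\min(i+1,n)$, Lemma~\ref{lem:smith} shows that all exponents of $\gamma$ are zero. So $\gamma$ is a unit modulo $q$.

\emph{The second power.} We claim that modulo $x^{3r-1}V$,
\begin{equation}\label{eq:second}
\Pi\cap x^{2r}V=x^{2r}q^{-2}\big(q\Pt+P\gamma\beta\big).
\end{equation}
By~\eqref{eq:powers}, $\pi(z^2)\in x^{2r}(\gamma\beta q^{-2}+q^{-1}\Pt)+x^{3r-1}V$. As $w$ ranges over $x^r\OO[Y]_{<n}\subseteq P$, the products $w\theta$ range over $x^{2r}q^{-1}\Pt$ modulo $x^{3r-1}V$. This gives one inclusion. For the other, use Lemma~\ref{lem:principal}(2) to write an element of $\Pi$ modulo $x^{3r}V$ as $w\theta+w'\pi(z^2)$, with $w\in\OO[Y]_{<n}$ and $w'\in P$. If $w$ has $x$-adic order $k$, then $w\theta$ has order exactly $k+r$ in $V/\Pt$, because $\gamma$ is a unit modulo $q$. So if the element lies in $x^{2r}V$, then $x^r$ divides $w$. This proves~\eqref{eq:second}.

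Let $\mu$ be the exponents of $\beta$ modulo $q$, which are also those of $\gamma\beta$. By~\eqref{eq:second}, \eqref{eq:levels} and Lemma~\ref{lem:smith}, we have $D_\mu(i)=D_{\lambda^{(1)}}(i)$ for $i<r-1$. In particular $\mu_{m+1}\ge r-1-m=h$. As in the proof of Lemma~\ref{lem:smith}, there is a monic $q_1$ of degree $m$ with $q_1\beta\in pq+x^h\Pt$ for some $p\in\Pt$. Thus
\[
\beta/q=p/q_1+O(x^h),\qquad\zeta=x^rp/q_1+O(x^{r+h}).
\]
The submodules $P\beta/q$ and $Pp/q_1$ of $V/\Pt$ have the same leading coefficients in orders below $h$. By Lemma~\ref{lem:smith}, $p$ has exponents $\lambda^{(1)}$ modulo $q_1$, so $x^m\in(p,q_1)$. In order $h-1$ these leading coefficients fill $\bar q_1^{-1}\kk[Y]/\kk[Y]$ and lie in $\bar q^{-1}\kk[Y]/\kk[Y]$. So $\bar q_1$ divides $\bar q$, and $\gamma$ is a unit modulo $qq_1$.

\emph{The higher powers.} Let $1\le J\le m$ and let $\mu^{(J)}$ be the exponents of $p^J$ modulo $q_1$. Lemma~\ref{lem:lower} and~\eqref{eq:levels} give
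\[
D_{\mu^{(J)}}(i)\le D_{\lambda^{(J)}}(i)\qquad\text{for }0\le i\le\sigma .
\]
The determinant of $p^J$ has order $mJ$, so $\mu^{(J)}$ and $\lambda^{(J)}$ have the same sum $mJ$. In particular both functions are equal to $m$ for $i\ge\sigma$. By~\eqref{eq:area} they coincide, and $\mu^{(J)}=\lambda^{(J)}$. Lemma~\ref{lem:toeplitz}(2) concludes the proof.
\end{proof}

\section{From a pattern to a complete intersection}

In \S\S\ref{ssec:three}--\ref{ssec:perturb} the field is arbitrary and $a\in\kk^m$ realises $\cZ$.

\subsection{A curve with three equations}\label{ssec:three}

Put
\[
q_0=(Y-1)^m,\qquad q_1=Y^m+\sum_{i<m}a_ix^{m-i}Y^i,\qquad q=q_0q_1,\qquad\kappa=e-d-n-2r\ge r .
\]
The polynomials $q_0$ and $q_1$ are coprime modulo $x$, so there is $u\in\OO[Y]_{<m}$ with $uq_1^m\equiv1\pmod{q_0}$. Let $B$ be the admissible curve given by
\[
\beta=q_0Y+x^\kappa u,\qquad g=qY^{e-n}-\beta,\qquad\Phi=x^rY^{e-n}.
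\]
The term $x^\kappa u$ serves to reduce the number of equations of $B$ to three. The element $f_1=x^n(qz-x^r\beta)$ vanishes on $B$ and has the form~\eqref{eq:surface}. For it we have exactly
\[
\theta=\frac{x^r}{q},\qquad\zeta=\frac{x^rY}{q_1}+\frac{x^{r+\kappa}u}{q}.
\]
So Lemma~\ref{lem:lower} applies with $\gamma=1$ and $p=Y$. By Lemma~\ref{lem:toeplitz}(1), the exponents of $Y^J$ modulo $q_1$ are $\lambda^{(J)}$. Note that $\deg\rho_m=d$.

\begin{lemma}\label{lem:three}
The ideal of $B$ is generated by three elements $f_1,f_2,f_3$. Their initial forms are congruent modulo $x$ to $y^nz$, $y^mz^2$ and $z^{m+2}$.
\end{lemma}
\begin{proof}
The element $f_1$ has initial form $(y-x)^my^mz$, and $f_1\equiv y^nz\pmod x$. The image of $z^{m+2}$ lies in $x^e\Lambda=x\nn^{e-1}B_0$, which gives an equation $f_3\in z^{m+2}+x\nn^{e-1}$.

To find $f_2$, start from $w=x^mq_1z^2-x^{m+r}Yz\in R$. By~\eqref{eq:powers},
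\[
\pi(w)=x^mq_1\Phi\theta+\frac{x^{e-d-m}u}{q_0q}
=x^mq_1\Phi\theta+x^{e-d-m}\,\frac{uq_1^m-1}{q_0\rho_m}+\frac{x^{e-d-m}}{q_0\rho_m}.
\]
Put $k=r-\sigma-d-m$, so that $k>m+2$. The first term lies in $x^{r+m}\Pt\theta\subseteq x^{r+m-n}P\theta+\Pt$, hence in $x^k\Pi$. The second term lies in $x^{e-d-m}\rho_m^{-1}\Pt$. Multiplying~\eqref{eq:lower} for $J=m$ by $x^k$ and using~\eqref{eq:estimates}, we see that it lies in $x^k\Pi+x^eV$. So there is $w'\in w+x^kR$ such that $\pi(w')$ is represented by
\[
\varepsilon=\frac{x^{e-d-m}}{q_0\rho_m}+\sum_{j\ge e}v_jx^j,\qquad\deg v_j<0 .
\]
Let $b=w'(\zeta)+g\varepsilon$. Then $b\in w'(\Phi)+g\Pt$. We have $g\varepsilon\in y^{e-d-m}+\pp$, and $w'(\zeta)\in\pp$ because $w'\in(x,z)$ and $x,\zeta\in\pp$. Hence $b\in\Pt\cap V_0=P$ and $b\equiv y^{e-d-m}\pmod{xP}$. Also $b\in P\cap x^kV=\nn^k$. So $f_2=w'-b$ vanishes on $B$ and has initial form $y^mz^2$.

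Modulo $x$ the three equations are
\[
y^nz,\qquad y^mz^2-y^{e-d-m},\qquad z^{m+2}.
\]
They generate an ideal that contains $y^{e-d}$. The quotient of $\kk[\![y,z]\!]$ by it is spanned by the $y^i$ with $i<e-d$ and by the $d$ monomials $y^{i-1}z^{J+1}$ indexed by the pairs $(J,i)$. So its length is at most $e$, which is the length of $B/xB$. Thus $f_1,f_2,f_3$ generate the ideal of $B$ modulo $x$. Since $x$ is a nonzerodivisor on $B$, they generate the ideal.
\end{proof}

\subsection{The Hilbert functions of the curve}

\begin{lemma}\label{lem:hilbert}
The curve $B$ satisfies $H_B^\pm=H^\pm$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:three}, the $\kk[x]$-module $\bigoplus M^j/M^{j+1}$ is generated by the $d$ monomials $y^{i-1}z^{J+1}$, whose degrees are the numbers $\omega_t\le n$. So for $j\ge n$ the $\OO$-module $M^j$ is generated by the images in $\Vbar$ of the elements
\begin{equation}\label{eq:generators}
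x^j\cdot x^{-J-1}Y^{i-1}\pi(z^{J+1}).
\end{equation}
Let $j\ge d+n+2$. The contribution of the term $x^{r+\kappa}u/q$ of $\zeta$ to~\eqref{eq:generators} has order at least $j+2r-2+\kappa\ge e$, so we may discard it. Then $x^{-1}\pi(z)=x^{r-1}/\rho_0$, and for $J\ge1$
\[
x^{-J-1}\pi(z^{J+1})\in x^{(r-1)(J+1)}\big(Y^J\rho_J^{-1}+\rho_{J-1}^{-1}\Pt\big).
\]
Consider the $\Pt$-modules
\[
\cN_J=\sum_{J'\le J}\Pt\,x^{(r-1)(J'+1)}Y^{J'}\rho_{J'}^{-1}\subseteq V/\Pt .
\]
Since $x^{r-1}\in(q_1,Y^J)$, induction on $J$ gives $\cN_J\supseteq x^{(r-1)(J+2)}\rho_J^{-1}\Pt$. This has two consequences. First, the elements~\eqref{eq:generators} span $x^j\cN_m$ over $\OO$. Second, for $1\le J\le m$,
\[
\cN_m\cap x^{(r-1)(J+1)}V=x^{(r-1)(J+1)}\rho_J^{-1}(q_1,Y^J)\Pt\qquad\text{modulo }x^{(r-1)(J+2)}V .
\]
Hence the leading coefficients of $\cN_m$ in order $i$ form a space of dimension $\#\{t\mid\nu_t\le i\}$. These spaces increase with $i$. They are $\kk[Y]$-submodules of $\kk(Y)/\kk[Y]$, so~\eqref{eq:maxrank} applies to them. Therefore the maps $\gr_i(x^j\cN_m)\to\gr_i\Vbar$ are injective up to some $i$ and surjective afterwards. It follows that $\gr_iM^j$ has dimension $\#\{t\mid\nu_t+j\le i<e-t\}$, and
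\[
\dim M^j=\sum_t\max(0,\,e-t-\nu_t-j).
\]
This gives $C_B^+(j)=C^+(j)$ for $j\ge d+n+2$. In particular the surjection $\bigoplus_t\kk[x](-\omega_t)\to\bigoplus M^j/M^{j+1}$ is injective in degree $d+n+2$, hence in all lower degrees. So $C_B^+=C^+$.

Next we show that $C_B^-\ge C^-$. For $j<e-2\sigma$ this follows from Lemma~\ref{lem:principal}(3), because the spaces $\cL_j$ increase and are bounded below by Lemma~\ref{lem:lower} and by Lemma~\ref{lem:smith} applied to $P\theta$. For $e-2\sigma\le j<e$ the space $\cL_j$ contains $\bar\rho_m^{-1}\kk[Y]/\kk[Y]$ by~\eqref{eq:lower}, so $C_B^-(j)\ge\min(d,e-1-j)=C^-(j)$. Finally, by~\eqref{eq:balance},
\[
\sum_jC_B^-(j)=\dim M=\sum_jC_B^+(j)=\sum_jC^-(j).
\]
Hence $C_B^-=C^-$.
\end{proof}

\subsection{Perturbing the equations}\label{ssec:perturb}

\begin{proposition}\label{prop:sufficiency}
If $\cZ$ is realisable over $\kk$, then $H_\cZ$ is a complete intersection sequence over $\kk$.
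\end{proposition}
\begin{proof}
The coefficient of $Y^{e-1}$ in a product defines a perfect $\OO$-bilinear pairing on $\Lambda$. Let $\Omega\subseteq\Lambda[x^{-1}]$ be the lattice dual to $B$. It is isomorphic to the canonical module $\Hom_\OO(B,\OO)\simeq\Ext^2_R(B,R)$. We have $\Lambda\subseteq\Omega\subseteq x^{1-e}\Lambda$, so $x^{2e}\Omega$ is an ideal of $B$ that contains $x^{2e}$.

The ring $B$ is Cohen--Macaulay, so the syzygies of $f_1,f_2,f_3$ are freely generated by the columns of a $3\times2$ matrix $\varphi$, and $\Ext^2_R(B,R)$ is the quotient of $R^2$ by the rows of $\varphi$. Hence $x^{2e}\Omega$ is generated by the images of two elements $h_1,h_2\in R$ whose relations are generated by these rows. One such relation is $(h_2,-h_1)$, so
\[
(c_1,c_2,c_3)\,\varphi=(h_2,-h_1)\qquad\text{for some }c_i\in R .
\]
Let $I=(f_1+x^{4e}c_1,\ f_2+x^{4e}c_2,\ f_3+x^{4e}c_3)$ and $A=R/I$. Since $A/x^{4e}A=B/x^{4e}B$, we have $H_A(j)=H^+(j)$ for $j<4e$. By Nakayama's lemma we also have $\mm^eA=x\mm^{e-1}A$.

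We claim that $(I:x^{3e})=I+x^e(h_1,h_2)$. Applying the columns of $\varphi$ to the generators of $I$ gives $x^{4e}h_1,x^{4e}h_2\in I$. Conversely, let $x^{3e}w=\sum v_i(f_i+x^{4e}c_i)$. Then $x^{3e}$ divides $\sum v_if_i$. As $x$ is a nonzerodivisor on $B$, the vector $v$ is a syzygy plus a multiple of $x^{3e}$. Substituting and dividing by $x^{3e}$ proves the claim.

The ideal $I'=(f_1,f_2,f_3)+x^e(h_1,h_2)$ contains $x^{3e}$, so $x^{4e}c_i\in\mm I'$. By Nakayama's lemma, $I+x^e(h_1,h_2)=I'$. Thus $x^{3e}A\simeq B/x^{3e}\Omega$. For $j\ge4e$ we obtain
\[
\mm^jA=x^{3e}\mm^{j-3e}A\simeq(x^{j-3e}\Lambda+x^{3e}\Omega)/x^{3e}\Omega .
\]
Passing to dual lattices shows that this module has the same length as $B/(B\cap x^{6e-j}\Lambda)$. So $\mm^{6e}A=0$ and $H_A(j)=H^-(6e-1-j)$ for $4e\le j<6e$. Hence $A$ is a finite complete intersection with Hilbert function $H_\cZ$.
\end{proof}

\subsection{Proofs of the main results}\label{ssec:proofs}

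Complete intersections are Gorenstein, so Propositions~\ref{prop:necessity} and~\ref{prop:sufficiency} prove Theorem~\ref{thm:patterns}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:staudt} and Proposition~\ref{prop:universal}, and put $H_\cE=H_\cZ$, $H'_\cE=H_{\cZ'}$. For a pattern of size $m$ the sequence is given by an explicit formula, and it has $6e$ entries bounded by $e+d$, where $e=10m^3(m+2)$. So the construction takes polynomial time. The remaining assertions follow from Theorem~\ref{thm:patterns}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fields}]
For (1) with $p=2$, use Example~\ref{ex:two} and Theorem~\ref{thm:patterns}. In the other cases take $H_\cE$, where $\cE$ is respectively $p=0$, $N\xi=1$, or the minimal polynomial of an integral primitive element of $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complexity}]
Theorem~\ref{thm:main} gives one reduction. For the other, let $H$ end in degree $s$. A Gorenstein quotient of $R$ of socle degree $s$ is given by its Macaulay dual generator, a polynomial of degree $s$. A complete intersection of socle degree $s$ is given by three polynomials of degree at most $s+1$. In both cases, prescribing the Hilbert function amounts to prescribing the ranks of matrices whose sizes are polynomial in $s$ and whose entries are linear in the unknown coefficients. A matrix has a given rank if and only if invertible matrices bring it to the corresponding normal form, and this is a system of equations of polynomial size. Finally, Boolean satisfiability reduces to solving equations over any field, by means of the equations $\xi^2=\xi$.
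\end{proof}

\end{document}
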